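\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Unconditional Finite-Dimensional Decompositions]{Unconditional Finite-Dimensional Decompositions in the $L_p$-Spaces of Free Group Factors}
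\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\ell_q(X)$ has an unconditional finite-dimensional decomposition (UFDD) whenever $X$ is a UMD space with a Schauder basis. The construction uses no filtration of the space, and so applies to non-hyperfinite von Neumann algebras. We obtain
(1) a Paley--Marcinkiewicz theorem for the free group factors: a single orthogonal decomposition of $L_2(L(\F_n))$ into finite-dimensional spaces of bounded operators is completely unconditional in $L_p(L(\F_n))$ for all $1<p<\infty$;
(2) a UFDD in every noncommutative $L_p$-space, $1<p<\infty$, that has a basis and is associated with a properly infinite algebra or a McDuff factor;
(3) a converse to a theorem of Aldous: if $X$ has a basis and $1<q<\infty$, then $L_q([0,1];X)$ has a UFDD exactly when $X$ is UMD.
\end{abstract}

\maketitle

\section{Introduction}

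A sequence $(E_k)$ of finite-dimensional subspaces of a Banach space $X$ is a \emph{finite-dimensional decomposition} (FDD) if each $x\in X$ has a unique expansion $x=\sum_kx_k$ with $x_k\in E_k$. It is \emph{unconditional} (a UFDD) if, in addition, there is $C<\infty$ with
\begin{equation}\label{eq:ufdd}
 \Big\|\sum_k\eps_kx_k\Big\|\le C\Big\|\sum_kx_k\Big\|
\end{equation}
for all finite sums with $x_k\in E_k$ and $\eps_k=\pm1$.

Paley \cite{Paley} and Marcinkiewicz \cite{Marc} showed that the Haar system is an unconditional basis of $L_p[0,1]$ for $1<p<\infty$. Thus one orthogonal system of bounded functions serves all these exponents at once.

For $p\ne2$, a noncommutative $L_p$-space over a $\mathrm{II}_1$ factor has no unconditional basis, by the work of Gordon and Lewis \cite{GL} on Schatten classes. The appropriate substitute is a UFDD. The $L_p$-spaces of the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$ have one, by results of Sukochev and Ferleger \cite{SF} and by the martingale inequalities of Pisier and Xu \cite{PX97}. It consists of the martingale differences along an increasing sequence of finite-dimensional subalgebras with dense union. Such a sequence exists only in a hyperfinite algebra.

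The basic non-hyperfinite examples are the free group factors $L(\F_n)$, $2\le n\le\infty$. Building on Haagerup's approximation theorem \cite{Haa}, Junge, Nielsen, Ruan and Xu \cite{JNRX} proved that $L_p(L(\F_n))$ has a completely bounded Schauder basis for each $1<p<\infty$. Junge and Ruan \cite{JR} extended this to a large class of groups. These are existence theorems, and they give no unconditionality. The lack of concrete coordinate systems is pointed out in \cite[Section~1]{MRX} and \cite[Section~1]{GP}. The decomposition by word length is not even an FDD when $p\notin[3/2,3]$, by Bo\.zejko and Fendler \cite{BF}. The unconditional decompositions along the subgroups $\F_n\subset\F_\infty$ \cite{PX97} and by initial letters \cite{MR} have infinite-dimensional summands, and the square functions in \cite{JLX} are not built from projections. Recently, Huang and Zhu \cite{HZ} showed that every seminormalized weakly null sequence in a UMD space has an unconditional subsequence, so this necessary condition for a UFDD is satisfied.

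These results leave the following question open. To our knowledge, its answer was not known for any non-hyperfinite algebra whose $L_p$-space has a basis.

\begin{question}\label{q}
Let $1<p<\infty$, $p\neq2$. Does $L_p(L(\F_n))$ have a UFDD?
\end{question}

We show that it does, and that the decomposition can be taken orthogonal and independent of $p$. The underlying construction belongs to Banach space theory, and we state its general form first.

\begin{theorem}\label{thm:umd}
Let $X$ be a UMD space with an FDD, and let $1\le q<\infty$. Then $\ell_q(X)$ has a UFDD.
\end{theorem}

For the free groups we carry out the construction with radial multipliers and finite quotients. This gives the full analogue of the Paley--Marcinkiewicz theorem.

\begin{theorem}\label{thm:main}
Let $\N=L(\F_n)$, $2\le n\le\infty$. There are finite-dimensional subspaces $H_k\subset\N$, pairwise orthogonal in $L_2(\N)$, which form a UFDD of $L_p(\N)$ for every $1<p<\infty$. Moreover, for each such $p$ there is $C_p<\infty$ with
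\begin{equation}\label{eq:main}
 \Big\|\sum_k\eps_kx_k\Big\|_{L_p(M_d\otimes\N)}
 \le C_p\Big\|\sum_kx_k\Big\|_{L_p(M_d\otimes\N)}
\end{equation}
for all $d\ge1$ and all finite sums with $x_k\in M_d\otimes H_k$ and $\eps_k=\pm1$.
\end{theorem}

Both proofs start from a Littlewood--Paley partition of the identity into overlapping finite-rank operators. One sharp cut of this partition is a bounded operation, but changing signs across infinitely many cuts need not be. We therefore take infinitely many copies of the space, and rotate neighbouring copies into one another on the overlaps. The resulting subspaces travel through the copies. Each can then be cut infinitely often, while each copy is cut only once.

Gradual rotations of this kind go back to Berg \cite{Berg} and to Voiculescu's proof of the homotopy invariance of quasidiagonality \cite{Voi91}; see also the smooth projections of Coifman and Meyer \cite{CM}. Turning an approximating operator into a projection by adding a finite-dimensional summand is a device of Johnson, Rosenthal and Zippin \cite{JRZ}, also used in \cite{JNRX}.

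Section~\ref{sec:app} contains the applications. We extend Theorem~\ref{thm:main} to virtually free groups and to symmetric operator spaces (Corollaries~\ref{cor:virtual} and \ref{cor:LP}). We show that an FDD of $L_p(\M)$ yields a UFDD when $\M$ is properly infinite or is a $\mathrm{II}_1$ factor with nontrivial fundamental group (Corollary~\ref{cor:vn}). Finally, we treat Bochner spaces and complemented subspaces of $L_p[0,1]$ (Corollaries~\ref{cor:bochner} and \ref{cor:Lp}).

\section{Preliminaries}\label{sec:prelim}

Zero summands are allowed in an FDD. We use the standard fact that finite-dimensional subspaces which have dense linear span and satisfy \eqref{eq:ufdd} form a UFDD.

\subsection{UMD spaces}
A Banach space $X$ is \emph{UMD} if there is $\beta<\infty$ such that
\begin{equation}\label{eq:umd}
 \E\Big\|\sum_k\xi_kd_k\Big\|^2\le\beta^2\,\E\Big\|\sum_kd_k\Big\|^2
\end{equation}
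for all finite $X$-valued martingale difference sequences $(d_k)$ and all predictable signs $(\xi_k)$. The class is unchanged if one uses only constant signs and dyadic martingales, or any exponent in $(1,\infty)$ in place of $2$. If $X$ is UMD, then $X$ is superreflexive and $L_q([0,1];X)$ is UMD for $1<q<\infty$. See \cite[Chapter~4]{HNVW} for these facts. The Haagerup space $L_p(\M)$ of any von Neumann algebra is UMD for $1<p<\infty$ \cite[Corollary~7.7]{PX03}.

Let $P_0=0,P_1,P_2,\dots$ be the partial sum projections of an FDD in a superreflexive space $X$. By the theorem of Gurarii--Gurarii and James \cite{James}, there are $\alpha<\infty$ and $1<r<\infty$ such that
\begin{equation}\label{eq:james}
 \Big(\sum_{i\ge1}\|(P_i-P_{i-1})x\|^r\Big)^{1/r}\le\alpha\|x\|\qquad(x\in X).
\end{equation}

\subsection{Noncommutative \texorpdfstring{$L_p$}{Lp}-spaces}
Until Section~\ref{sec:app}, every von Neumann algebra $\N$ carries a faithful normal finite trace $\tau$. We give $M_d\otimes\N$ the trace $\Tr\otimes\tau$, and a direct sum the sum of the traces. For a linear map $T$ between subspaces of two such algebras and $1\le p\le\infty$, put
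\[
 \|T\|_{\cb,p}=\sup_{d\ge1}\|\id_{M_d}\otimes T\|_{L_p\to L_p}.
\]
This is the completely bounded norm on $L_p$ \cite[Lemma~1.7]{Pis}. For maps defined on the whole algebra, these norms obey the Riesz--Thorin theorem. The $L_2$-adjoint satisfies $\|T^*\|_{\cb,p}=\|T\|_{\cb,p'}$, where $1/p+1/p'=1$.

The theorem of Pisier and Xu \cite{PX97} gives, for $1<p<\infty$, a constant $\kappa_p$ such that
\begin{equation}\label{eq:PX}
 \Big\|b_0\mathcal E_0+\sum_{k=1}^Nb_k(\mathcal E_k-\mathcal E_{k-1})\Big\|_{\cb,p}\le\kappa_p\max_k|b_k|
\end{equation}
for real $b_k$, whenever the $\mathcal E_k$ are the trace-preserving conditional expectations onto an increasing sequence of subalgebras.

We say that $\N_0$ \emph{embeds} in $\N$ if there is a normal injective $*$-homomorphism $\N_0\to\N$, possibly nonunital, that multiplies the trace by a positive constant. For linear subspaces $V\subset\N$ and $V'\subset\N'$, we write $V\sim V'$ if there is a linear bijection $U:V\to V'$ which preserves the $L_2$-norm and satisfies
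\[
 \|U\|_{\cb,p}+\|U^{-1}\|_{\cb,p}<\infty\qquad(1\le p\le\infty).
\]
This is an equivalence relation, and it respects finite direct sums.

Voiculescu \cite{Voi90} proved that $M_k(L(\F_\infty))\cong L(\F_\infty)$ for every $k$. In particular, every corner of $L(\F_\infty)$ of trace $2^{-i}$ is isomorphic to $L(\F_\infty)$. The next lemma is the decomposition argument of Haagerup, Rosenthal and Sukochev \cite[Section~7]{HRS}, arranged so that one map works for all $p$.

\begin{lemma}\label{lem:pel}
Let $\M=L(\F_\infty)$. If $\N$ embeds in $\M$ and $\M$ embeds in $\N$, then $\N\sim\M$.
\end{lemma}

\begin{proof}
Suppose that $\iota:\N_0\to\N_1$ is an embedding which multiplies the trace by $c$. The orthogonal projection $\mathcal E$ of $\N_1$ onto $\iota(\N_0)$ is a compression followed by a conditional expectation, so $\|\mathcal E\|_{\cb,p}\le1$ for all $p$. The map $x\mapsto(c^{1/2}\iota^{-1}\mathcal Ex,\,x-\mathcal Ex)$ therefore gives
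\begin{equation}\label{eq:split}
 \N_1\sim\N_0\oplus\ker\mathcal E .
\end{equation}

Let $\D(\N_0)$ be the algebra of bounded sequences $(x_i)_{i\ge1}$ in $\N_0$, with the trace $\sum_i2^{-i}\tau(x_i)$. The map $(x_i)\mapsto2^{-1/2}(x_1,(x_2,x_3,\dots))$ gives $\D(\N_0)\sim\N_0\oplus\D(\N_0)$.

If $\N_0$ embeds in $\M$, then so does $\D(\N_0)$, by using orthogonal corners of traces $2^{-i}$. By \eqref{eq:split}, there is a subspace $W$ with
\[
 \M\sim\D(\N_0)\oplus W\sim\N_0\oplus\D(\N_0)\oplus W\sim\N_0\oplus\M .
\]
Apply this with $\N_0=\M$ and with $\N_0=\N$. As $\M$ embeds in $\N$, for some subspace $W'$ we obtain
\[
 \N\sim\M\oplus W'\sim\M\oplus\M\oplus W'\sim\M\oplus\N\sim\M.\qedhere
\]
\end{proof}

\subsection{Radial multipliers and finite quotients}
Let $\F=\F_2$. We write $|g|$ for the word length and $\lambda$ for the left regular representation of any group. A function $\sigma$ on the nonnegative integers defines the \emph{radial multiplier} $\lambda(g)\mapsto\sigma(|g|)\lambda(g)$. The projection $\chi_m$ onto the words of length $m\ge1$ satisfies
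\begin{equation}\label{eq:BP}
 \|\chi_m\|_{\cb,p}\le2m\qquad(1\le p\le\infty).
\end{equation}
For $p=\infty$ this is the Bo\.zejko--Picardello estimate; see \cite[Section~12.3]{BO}. The other cases follow by duality and interpolation.

Let $\Theta_t$ be the radial multiplier with symbol $m\mapsto e^{-tm}$. The following consequence of a Rota-type dilation is known (see \cite[Chapter~10]{JLX}), and we include the short proof.

\begin{lemma}\label{lem:poisson}
Let $1<p<\infty$ and $1\ge t_0>t_1>\dots>t_N>0$. Then $\|\Theta_{t_k}\|_{\cb,p}\le1$, and for real $b_k$,
\[
 \Big\|b_0\Theta_{t_0}+\sum_{k=1}^Nb_k(\Theta_{t_k}-\Theta_{t_{k-1}})\Big\|_{\cb,p}\le\kappa_p\max_k|b_k|.
\]
\end{lemma}

\begin{proof}
Let $H$ be the real $\ell_2$-space over the edges of the Cayley tree, with an invariant orientation. The signed indicator $\omega(g)\in H$ of the geodesic from $e$ to $g$ is a cocycle, and $\|\omega(g)\|^2=|g|$. Let $W$ be an isonormal Gaussian process over $L_2([0,1];H)$ on a probability space $\Omega$, with the associated Gaussian action of $\F$. Then
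\[
 \pi(\lambda(g))=e^{iW(\one_{[0,1]}\otimes\omega(g))}\lambda(g)
\]
defines a trace-preserving embedding of $L(\F)$ in $L_\infty(\Omega)\rtimes\F$.

The variables $W(\zeta)$ with $\zeta$ supported in $[t,1]$ generate an invariant $\sigma$-algebra. Let $\mathcal E_{(t)}$ be the conditional expectation onto the corresponding crossed product. Then
\[
 \mathcal E_{(t)}\pi(\lambda(g))=e^{-t|g|/2}e^{iW(\one_{[t,1]}\otimes\omega(g))}\lambda(g).
\]
Taking inner products of two such vectors shows that $\pi^*\mathcal E_{(t)}\pi=\Theta_t$. The maps $\pi$, $\pi^*$ and $\mathcal E_{(t)}$ are completely contractive on $L_p$, and the range of $\mathcal E_{(t)}$ increases as $t$ decreases. Now apply \eqref{eq:PX}.
\end{proof}

We also need to compare $L_p$-norms on $\F$ and on its finite quotients, uniformly in the matrix coefficients. Comparisons of this type are obtained with ultraproducts in \cite{Junge,JR}. Here is a direct argument.

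\begin{lemma}\label{lem:quot}
Let $\Lambda\subset\F$ be finite and $1\le p<2$. There is an integer $N\geq1$ with the following property. If $\theta$ is a homomorphism from $\F$ to a group and $\ker\theta\cap(\Lambda^{-1}\Lambda)^N=\{e\}$, then
\[
 \Big\|\sum_{g\in\Lambda}a_g\otimes\lambda(\theta g)\Big\|_p\le2\Big\|\sum_{g\in\Lambda}a_g\otimes\lambda(g)\Big\|_p
 \qquad(d\ge1,\ a_g\in M_d).
\]
\end{lemma}

\begin{proof}
Choose first $L>0$ and then $\delta>0$ so that
\begin{equation}\label{eq:Ldelta}
 |\Lambda|\Big(\frac{2L^{-p}}p+\frac{2\delta L^{2-p}}{2-p}\Big)\le1 .
\end{equation}
Choose a polynomial $Q$ within $\delta$ of $1/\max\{1,t\}$ on $[0,L^2|\Lambda|^2]$, and put $N=\deg Q+1$.

Let $x=\sum a_g\otimes\lambda(g)$ and $x'=\sum a_g\otimes\lambda(\theta g)$. Write $\mu_t$ for the generalized singular values, and put $\Phi(y)=\int_0^\infty\min\{\mu_t(y)^2,1\}\,dt$. Fubini's theorem gives
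\begin{equation}\label{eq:Phi}
 \int_0^\infty\Phi(y/s)s^{p-1}\,ds=\Big(\frac1p+\frac1{2-p}\Big)\|y\|_p^p,
\end{equation}
and the constant on the right is at least $1$.

For $s>0$, let $a_{g,s}=a_g\one_{[0,Ls]}(|a_g|)$. Define $x_s,x'_s$ as $x,x'$, but with these coefficients. The right supports of $x-x_s$ and $x'-x_s'$ have trace at most
\[
 \nu(s)=\sum_g\Tr\one_{(Ls,\infty)}(|a_g|).
\]
Hence $\mu_{t+\nu(s)}(x)\le\mu_t(x_s)$ and $\mu_{t+\nu(s)}(x_s)\le\mu_t(x)$, by \cite[Lemma~2.5]{FK}. It follows that $|\Phi(x/s)-\Phi(x_s/s)|\le\nu(s)$, and the same holds for $x'$.

Let $y$ be either $x_s/s$ or $x_s'/s$. Then $\|y\|_\infty\le L|\Lambda|$, so
\[
 \big|\Phi(y)-(\Tr\otimes\tau)(y^*y\,Q(y^*y))\big|\le\delta\|y\|_2^2=\delta s^{-2}\sum_g\|a_{g,s}\|_2^2 .
\]
The trace appearing here involves only words in $(\Lambda^{-1}\Lambda)^N$, so it is the same for both choices of $y$. Consequently,
\[
 |\Phi(x'/s)-\Phi(x/s)|\le2\nu(s)+2\delta s^{-2}\sum_g\|a_{g,s}\|_2^2 .
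\]
Integrate this against $s^{p-1}ds$. A singular value $\mu$ of $a_g$ contributes to the first term when $s<\mu/L$, and to the second when $s\ge\mu/L$. Since $\|a_g\|_p\le\|x\|_p$, we get
\[
 \|x'\|_p^p-\|x\|_p^p
 \overset{\eqref{eq:Phi}}{\le}\Big(\frac{2L^{-p}}p+\frac{2\delta L^{2-p}}{2-p}\Big)\sum_g\|a_g\|_p^p
 \overset{\eqref{eq:Ldelta}}{\le}\|x\|_p^p .\qedhere
\]
\end{proof}

\subsection{Littlewood--Paley systems and cuts}
We now describe the construction shared by the two theorems.

\begin{definition}\label{def:system}
Let $X$ be a Banach space and $K\ge1$. Let $F_1,F_1',F_2,F_2',\dots$ be finite-dimensional subspaces whose algebraic sum $X_0$ is direct and dense in $X$, and let $T_k:F_k\to F_k$ be linear. For a bounded real sequence $b=(b_k)_{k\ge0}$, define $M_b$ on $X_0$ by
\[
 M_b=b_{k-1}T_k+b_k(\id-T_k)\ \text{ on }F_k,\qquad M_b=b_k\,\id\ \text{ on }F_k'.
\]
We call these data a \emph{$K$-system} if $\|M_b\|\le K\|b\|_\infty$ for every $b$.

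A \emph{cut at level $k$} consists of a finite-dimensional normed space $G_k$ and a bounded projection $\Pi_k$ on $X\oplus G_k$ such that
\begin{enumerate}
\item $\Pi_k$ is the identity on $F_1,F_1',\dots,F_{k-1}',F_k$;
\item $\Pi_k$ vanishes on $F_{k+1},F_{k+1}',F_{k+2},\dots$;
\item $\Pi_k$ leaves $F_k'\oplus G_k$ invariant.
\end{enumerate}
\end{definition}

The subspaces $F_k,F_k'$ are not required to form an FDD. For a $K$-system, use power series to define
\[
 A_k=\sin\big(\tfrac\pi2T_k\big),\qquad B_k=\cos\big(\tfrac\pi2T_k\big).
\]
These operators on $F_k$ commute, and $A_k^2+B_k^2=\id$. Define $N_b$ and $O_b$ on $X_0$ by
\begin{align*}
 N_b&=b_{k-1}A_k^2+b_kB_k^2\ \text{ on }F_k,& N_b&=b_k\,\id\ \text{ on }F_k',\\
 O_b&=b_kA_kB_k\ \text{ on }F_k,& O_b&=0\ \text{ on }F_k'.
\end{align*}

\begin{lemma}\label{lem:calculus}
There is $K'\ge1$, depending only on $K$, such that $\|N_b\|\le K'\|b\|_\infty$ and $\|O_b\|\le K'\|b\|_\infty$.
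\end{lemma}

\begin{proof}
Let $f$ be an entire function with real Taylor coefficients and $f(0)=f(1)=0$. Write $f(z)=z(1-z)g(z)$ with $g(z)=\sum_ng_nz^n$. Let $R_{f,b}$ equal $b_kf(T_k)$ on $F_k$ and $0$ on $F_k'$.

Fix a residue $r$ modulo $3$, and put
\[
 b_k'=b_{k+1}\one_{\{k+1\equiv r\}},\qquad b_k''=\one_{\{k\equiv r\}} .
\]
On each $F_k'$, one of $M_{b'}$ and $M_{b''}$ vanishes. On $F_k$, the first vanishes if $k\equiv r+1$, and the second vanishes if $k\equiv r+2$. If $k\equiv r$, they equal $b_kT_k$ and $\id-T_k$ on $F_k$, respectively. Hence the bounded operator
\[
 M_{b'}M_{b''}\,g(\id-M_{b''})
\]
equals $b_kf(T_k)$ on $F_k$ for $k\equiv r$, and vanishes on all other summands of $X_0$. Adding over the three residues gives
\[
 \|R_{f,b}\|\le3K^2\|b\|_\infty\sum_n|g_n|(1+K)^n .
\]
Finally, $O_b=R_{f,b}$ for $f(z)=\frac12\sin(\pi z)$, and $N_b-M_b=R_{f,c}$ for $f(z)=\sin^2(\pi z/2)-z$ and $c_k=b_{k-1}-b_k$.
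\end{proof}

Consider the directed graph with vertices $(k,j)$, $k\ge0$, $j\in\Z$, and with the edges
\begin{equation}\label{eq:edges}
 (k-1,j)\to(k,j+1),\qquad(k-1,j+1)\to(k,j)\qquad(k\ge1,\ k+j\text{ odd}).
\end{equation}
We call $j$ the \emph{row} of $(k,j)$. The graph is the disjoint union of the infinite paths
\[
 \mathcal P_a=\{(k,\,a+(-1)^ak):k\ge0\},\qquad a\in\Z .
\]
Fix a map $a:\Z\to\Z$ which takes every value infinitely often, such that $a(j)$ is even and less than $j$ for $j>0$, and $a(j)$ is odd and greater than $j$ for $j\le0$. Put
\[
 m(j)=|j-a(j)|\ge1,
\]
and call the vertices $(m(j),j)$ \emph{marked}. The vertex $(m(j),j)$ lies on $\mathcal P_{a(j)}$. Thus \emph{each row contains exactly one marked vertex, and each path contains infinitely many}. The marked vertices divide the paths into finite \emph{segments}, and consecutive segments on a path share an endpoint.

\begin{proposition}\label{prop:key}
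Let $1\le q<\infty$. Suppose that $X$ has a $K$-system, and cuts $(G_k,\Pi_k)$ at all levels with $\|\Pi_k\|\le K$ on $X\oplus_qG_k$. Let $w_j>0$ satisfy $w_{j\pm1}\le2^qw_j$, and put
\[
 Y=\Big\{(y_j)_{j\in\Z}:\ y_j\in X\oplus_qG_{m(j)},\ \ \|y\|^q=\sum_jw_j\|y_j\|^q<\infty\Big\}.
\]
Then $Y$ has a UFDD $(Y_I)$, indexed by the segments, whose constant depends only on $K$. The spaces $Y_I$ consist of finitely supported sequences with entries in $X_0\oplus G_{m(j)}$. They depend only on the linear data $F_k,F_k',T_k,G_k,\Pi_k$, and not on the norms, $q$ or the weights.

Suppose in addition that $X$ and the $G_k$ are Hilbert spaces, $q=2$, $w_j=1$, the summands of $X_0$ are orthogonal, and all $T_k$ and $\Pi_k$ are self-adjoint. Then the $Y_I$ are pairwise orthogonal.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We define the subspaces. Let $Y_0\subset Y$ be the dense subspace of finitely supported sequences with entries in $X_0\oplus G_{m(j)}$. Write $x^{[j]}$ for the vector $x$ placed in coordinate $j$. To the two edges in \eqref{eq:edges} we attach, respectively, the spaces
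\[
 \{(A_kx)^{[j]}+(B_kx)^{[j+1]}:x\in F_k\},\qquad
 \{-(B_kx)^{[j]}+(A_kx)^{[j+1]}:x\in F_k\}.
\]
Their direct sum is $F_k^{[j]}\oplus F_k^{[j+1]}$, because
\[
 \begin{pmatrix}A_k&-B_k\\B_k&A_k\end{pmatrix}^{-1}=\begin{pmatrix}A_k&B_k\\-B_k&A_k\end{pmatrix}.
\]
For fixed $k$, the pairs $\{j,j+1\}$ with $k+j$ odd partition $\Z$.

For a segment $I$, let $Y_I$ be the sum of the following spaces:
\begin{itemize}
\item the spaces attached to the edges of $I$;
\item $(F_k')^{[j]}$, for each interior vertex $(k,j)$ of $I$;
\item $\big(\Pi_k(F_k'\oplus G_k)\big)^{[j]}$, where $(k,j)$ is the last vertex of $I$;
\item $\big((\id-\Pi_k)(F_k'\oplus G_k)\big)^{[j]}$, if the first vertex $(k,j)$ of $I$ is marked.
\end{itemize}
Each $Y_I$ is finite-dimensional, and $Y_0$ is the algebraic direct sum of the $Y_I$. Under the additional assumptions, all the splittings used here are orthogonal.

\medskip\noindent
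\textbf{Step 2.} Assign a sign to each segment, and let $U$ be the operator on $Y_0$ which multiplies $Y_I$ by the sign of $I$. We compute the matrix of $U$.

Let $\eps^+(k,j)$ be the sign of the edge leaving $(k,j)$. For $k\ge1$, let $\eps^-(k,j)$ be the sign of the edge entering it. Then
\begin{equation}\label{eq:match}
 \eps^-(k,j)=\eps^+(k,j)\qquad(k\ge1,\ k\ne m(j)).
\end{equation}
If the two edges in \eqref{eq:edges} have signs $\eps$ and $\eps'$, then $U$ acts on $F_k^{[j]}\oplus F_k^{[j+1]}$ by
\[
 \begin{pmatrix}\eps A_k^2+\eps'B_k^2&(\eps-\eps')A_kB_k\\(\eps-\eps')A_kB_k&\eps'A_k^2+\eps B_k^2\end{pmatrix}.
\]
Therefore
\[
 (Uy)_j=D_jy_j+C_jy_{j+1}+C_{j-1}y_{j-1},
\]
with entries as follows. The operator $C_j$ annihilates the $G$-component, and on $X_0$ it equals $O_b$ for some $b$ with $\|b\|_\infty\le2$. Writing $m=m(j)$, the diagonal entry is
\begin{equation}\label{eq:diag}
 D_j=\begin{cases}
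 \eps^+(k-1,j)A_k^2+\eps^-(k,j)B_k^2&\text{on }F_k,\\
 \eps^+(k,j)\,\id&\text{on }F_k',\ k\ne m,\\
 \eps^-(m,j)\Pi_m+\eps^+(m,j)(\id-\Pi_m)&\text{on }F_m'\oplus G_m .
 \end{cases}
\end{equation}

\medskip\noindent
\textbf{Step 3.} We estimate $U$. Lemma~\ref{lem:calculus} gives $\|C_j\|\le2K'$. For the diagonal entry, put
\[
 b_k^-=\begin{cases}\eps^+(k,j),&k<m,\\ \eps^-(m,j),&k\ge m,\end{cases}
 \qquad
 b_k^+=\begin{cases}\eps^+(m,j),&k<m,\\ \eps^+(k,j),&k\ge m.\end{cases}
\]
Then
\[
 D_j=(N_{b^-}\oplus b_m^-\,\id)\,\Pi_m+(N_{b^+}\oplus b_m^+\,\id)(\id-\Pi_m).
\]
Indeed, the right side is $N_{b^-}$ on the summands preceding $F_m'$, and $N_{b^+}$ on those following $F_m'$. There it agrees with \eqref{eq:diag} by \eqref{eq:match}. On the $\Pi_m$-invariant space $F_m'\oplus G_m$ it equals $b_m^-\Pi_m+b_m^+(\id-\Pi_m)$, as required.

Thus $\|D_j\|\le K'(2K+1)$. The condition on the weights now gives
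\[
 \|U\|\le K'(2K+1)+8K'.
\]
This proves \eqref{eq:ufdd} for the family $(Y_I)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:umd} and \ref{thm:main}}\label{sec:proofs}

Let $(P_i)_{i\ge0}$, with $P_0=0$, be the partial sum projections of an FDD. A finite sequence $(z_l)$ is a \emph{skipped block sequence} if $z_l\in(P_{j_l}-P_{i_l})X$ for some $0\le i_1<j_1<i_2<j_2<\cdots$.

The next lemma is a uniform version, for blocks, of the subsequence theorem of Huang and Zhu \cite{HZ}. As in their proof, Mazur's lemma links weakly null sequences to martingale transforms. We apply it to a concave function of the kind introduced by Burkholder \cite{Burk}.

\begin{lemma}\label{lem:skipped}
Let $X$ be a UMD space with an FDD. After replacing $(P_i)$ by a subsequence, there is $K_0<\infty$ such that
\[
 \Big\|\sum_l\eps_lz_l\Big\|\le K_0\Big\|\sum_lz_l\Big\|
\]
for all skipped block sequences $(z_l)$ and all signs $\eps_l$.
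\end{lemma}

\begin{proof}
For $x,y\in X$, put
\[
 V(x,y)=\sup\big\{\E\|y+g\|-\E\|x+f\|^2\big\}.
\]
The supremum is over all $f=\sum_kd_k$ and $g=\sum_k\xi_kd_k$ as in \eqref{eq:umd}, defined on finite probability spaces. Taking $f=g=0$ gives
\begin{equation}\label{eq:Vlower}
 V(x,y)\ge\|y\|-\|x\|^2 .
\end{equation}
If $\|x\|,\|y\|\le R$ and $t^2=\E\|f\|^2$, the quantity in braces is at most $R+\beta t-(t-R)_+^2$. Thus $V$ is bounded on bounded sets. By \eqref{eq:Vlower}, the supremum may be restricted to $t\le t_0$, with $t_0$ depending only on $R$ and $\beta$. Hence $V$ is also Lipschitz on bounded sets.

For $\eps=\pm1$, the function $h\mapsto V(x+h,y+\eps h)$ is concave. To see this, let $h=\theta_1h_1+\theta_2h_2$ be a convex combination. Take a first martingale difference which equals $h_i-h$ with probability $\theta_i$, and give it the sign $\eps$. On the $i$-th event, continue with a pair $(f,g)$ that is nearly optimal for $V(x+h_i,y+\eps h_i)$.

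We claim that for each finite-dimensional $E\subset X$ and all $R,\delta>0$, there is $n$ such that
\begin{equation}\label{eq:Vstep}
 V(x+h,y+\eps h)\le V(x,y)+\delta
\end{equation}
whenever $\eps=\pm1$ and $x,y\in E$, $h\in\ker P_n$ have norms at most $R$. Otherwise, take counterexamples for every $n$, and pass to a subsequence along which $x_n\to x$, $y_n\to y$ and $\eps$ is constant. By the Lipschitz property, $h_n$ eventually lies in the closed convex set
\[
 \{h:V(x+h,y+\eps h)\ge V(x,y)+\delta/2\}.
\]
Since $X$ is reflexive and $\bigcap_n\ker P_n=\{0\}$, the vectors $h_n$ tend weakly to $0$. By Mazur's lemma the set contains $0$, which is absurd. This proves the claim.

Let $\Lambda=\sup_i\|P_i\|$. By the claim, we may pass to a subsequence of $(P_i)$ so that, for every $i\ge1$, \eqref{eq:Vstep} holds with
\[
 E=P_iX,\qquad R=2\Lambda i,\qquad\delta=2^{-i},\qquad n=i+1.
\]
Let $z_1,\dots,z_N$ be a skipped block sequence whose sum has norm $1$. Put $x_l=\sum_{k\le l}z_k$ and $y_l=\sum_{k\le l}\eps_kz_k$. We have $\|z_k\|\le2\Lambda$, so $x_l$, $y_l$ and $z_{l+1}$ have norms at most $2\Lambda j_l$. Moreover, $x_l,y_l\in P_{j_l}X$ and $z_{l+1}\in\ker P_{j_l+1}$. Thus
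\[
 \|y_N\|-1\overset{\eqref{eq:Vlower}}{\le}V(x_N,y_N)
 \overset{\eqref{eq:Vstep}}{\le}V(x_1,y_1)+\sum_l2^{-j_l}
 \le\sup_{\|x\|,\|y\|\le2\Lambda}V(x,y)+1.\qedhere
\]
\end{proof}

We remove the gaps between the blocks by averaging. This is a form of Johnson's method of killing the overlap \cite{Joh}; compare \cite{JZ}.

\begin{proof}[Proof of Theorem \ref{thm:umd}]
Take $(P_i)$ and $K_0$ from Lemma~\ref{lem:skipped}, and $\alpha,r$ from \eqref{eq:james}. Choose $0=n_0<n_1<\cdots$ so that the intervals $J_k=\{n_{k-1}+1,\dots,n_k\}$ satisfy $\alpha|J_k|^{-1/r}\le2^{-k}$. Put $S_0=0$ and, for $k\ge1$,
\[
 S_k=\frac1{|J_k|}\sum_{i\in J_k}P_i,\qquad F_k=(P_{n_k}-P_{n_{k-1}})X,\qquad F_k'=\{0\},\qquad T_k=S_k|_{F_k}.
\]
The operator $S_k$ is the identity on $F_l$ for $l<k$, and is zero on $F_l$ for $l>k$. Hence $M_b=\sum_{k\ge0}b_k(S_{k+1}-S_k)$ on $X_0$.

Let $x\in X_0$ and $b_k=\pm1$. Put $i_0=0$, and choose each $i_k\in J_k$ uniformly at random. For $k\ge0$, set
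\[
 z_k=(P_{i_{k+1}-1}-P_{i_k})x,\qquad e_k=(P_{i_{k+1}}-P_{i_{k+1}-1})x .
\]
Then $x=\sum_k(z_k+e_k)$ and $M_bx=\E\sum_kb_k(z_k+e_k)$, and both sums are finite. By \eqref{eq:james} and H\"older's inequality, $\E\|e_k\|\le2^{-k-1}\|x\|$. The nonzero $z_k$ form a skipped block sequence. Therefore
\[
 \|M_bx\|\le\E\Big(K_0\Big\|x-\sum_ke_k\Big\|+\sum_k\|e_k\|\Big)\le(2K_0+1)\|x\|.
\]
By convexity, the same bound holds for all real $b$ with $\|b\|_\infty\le1$.

We have obtained a $(2K_0+1)$-system. The choices $G_k=\{0\}$ and $\Pi_k=P_{n_k}$ give uniformly bounded cuts. Proposition~\ref{prop:key}, with $w_j=1$, yields a UFDD of $\ell_q(\Z;X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We build one system and one family of cuts on $\F=\F_2$ which are bounded for all $1<p<\infty$.

\medskip\noindent
\textbf{Step 1.} We construct the system. Choose $1>t_1>t_2>\cdots>0$ and integers $0=R_0<R_1<\cdots$ recursively, first $t_l$ and then $R_l$, so that
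\[
 \sum_{m=1}^{R_{l-1}}2m(1-e^{-t_lm})+\sum_{m>R_l}2me^{-t_lm}\le2^{-l}.
\]
Let $S_l$ be the radial multiplier with symbol
\[
 \sigma_l(m)=\begin{cases}1,&m\le R_{l-1},\\ e^{-t_lm},&R_{l-1}<m\le R_l,\\0,&m>R_l.\end{cases}
\]
By \eqref{eq:BP} and Lemma~\ref{lem:poisson}, for $1<p<\infty$ we have
\begin{equation}\label{eq:close}
 \|S_l-\Theta_{t_l}\|_{\cb,p}\le2^{-l},\qquad\|S_l\|_{\cb,p}\le2 .
\end{equation}
Let $Z_1$ be spanned by the $\lambda(g)$ with $|g|\le R_1$. For $l\ge2$, let $Z_l$ be spanned by those with $R_{l-1}<|g|\le R_l$. Put
\[
 F_k=Z_{2k-1},\qquad F_k'=Z_{2k},\qquad T_k=S_{2k-1}|_{F_k}.
\]
Then $X_0$ is the group algebra, on which
\[
 M_b=b_0S_1+\sum_{k\ge1}b_k(S_{2k+1}-S_{2k-1}).
\]
The sum is finite on each element of $M_d\otimes X_0$. Hence Lemma~\ref{lem:poisson} and \eqref{eq:close} give
\begin{equation}\label{eq:Mb}
 \|M_b\|_{\cb,p}\le(\kappa_p+2)\|b\|_\infty\qquad(1<p<\infty).
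\end{equation}

\medskip\noindent
\textbf{Step 2.} We construct the cuts. Fix $k\ge1$, let $\Lambda_k$ be the ball of radius $R_{2k}$, and put $p_k=2k+2$. Let $N\ge k+1$ be at least the integer given by Lemma~\ref{lem:quot} for $\Lambda_k$ and the exponent $p_k'$. As $\F$ is residually finite, there is a homomorphism $\theta_k$ onto a finite group $\Gamma_k$ whose kernel meets $(\Lambda_k^{-1}\Lambda_k)^N$ only in $e$.

Let $\iota_k\lambda(g)=\lambda(\theta_kg)$ for $g\in\Lambda_k$. Lemma~\ref{lem:quot} gives $\|\iota_k\|_{\cb,p_k'}\le2$. Also $\|\iota_k\|_{\cb,p_k}=1$, because $\id\otimes\iota_k$ preserves the trace of $(x^*x)^{k+1}$. Define
\[
 u_k=\iota_kS_{2k}:L(\F)\to L(\Gamma_k),\qquad v_k=u_k^* .
\]
By \eqref{eq:close}, interpolation and duality,
\[
 \|u_k\|_{\cb,p}\le4,\qquad\|v_k\|_{\cb,p}\le4\qquad(p_k'\le p\le p_k).
\]
A fixed $p\in(1,\infty)$ lies in this range for all but finitely many $k$. The remaining $u_k$ and $v_k$ have finite rank and are completely bounded as well. Thus, for each $p$, these norms are bounded uniformly in $k$.

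Consider the entire functions $h_1(z)=z^{-2}\sin^2(\pi z/2)$ and $h_2(z)=(2z)^{-1}\sin(\pi z)$. Put $G_k=L(\Gamma_k)$, write $S=S_{2k}$, and define on $L(\F)\oplus G_k$
\[
 \Pi_k=\begin{pmatrix}S^2h_1(S)&h_2(S)v_k\\u_kh_2(S)&\id-u_kh_1(S)v_k\end{pmatrix}.
\]
Expanding $h_1$ and $h_2$ in power series and using \eqref{eq:close}, we obtain
\begin{equation}\label{eq:Pi}
 \sup_k\|\Pi_k\|_{\cb,p}<\infty\qquad(1<p<\infty).
\end{equation}

Note that $\theta_k$ is injective on $\Lambda_k$. For $g\in\Lambda_k$, put $\varphi=\frac\pi2\sigma_{2k}(|g|)$. On the span of $\lambda(g)\oplus0$ and $0\oplus\lambda(\theta_kg)$, the operator $\Pi_k$ has the matrix
\[
 \begin{pmatrix}\sin^2\varphi&\sin\varphi\cos\varphi\\ \sin\varphi\cos\varphi&\cos^2\varphi\end{pmatrix},
\]
which equals $\operatorname{diag}(1,0)$ when $|g|\le R_{2k-1}$. Further, $\Pi_k$ annihilates $\lambda(g)\oplus0$ for $g\notin\Lambda_k$, and fixes $0\oplus\lambda(h)$ for $h\notin\theta_k(\Lambda_k)$. So $\Pi_k$ is an orthogonal projection on $L_2$, and it satisfies conditions (1)--(3) of Definition~\ref{def:system}.

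\medskip\noindent
\textbf{Step 3.} We prove the conclusion of the theorem for the algebra
\[
 \A=\bigoplus_{j\in\Z}\big(L(\F)\oplus L(\Gamma_{m(j)})\big),\qquad
 \tau_\A\big((x_j\oplus x_j')_j\big)=\sum_j2^{-|j|}\big(\tau(x_j)+\tau(x_j')\big).
\]
Fix $1<p<\infty$. By \eqref{eq:Mb} and \eqref{eq:Pi}, Proposition~\ref{prop:key} applies with
\[
 X=L_p(L(\F)),\qquad q=p,\qquad w_j=2^{|j|(p/2-1)},
\]
and with the $L_p$-norm on $G_k$. The map $J(y_j)=(2^{|j|/2}y_j)$ is an isometry of $Y$ onto $L_p(\A)$.

Neither $J$ nor the spaces $Y_I$ depend on $p$. Hence the finite-dimensional spaces $JY_I\subset\A$ form a UFDD of every $L_p(\A)$, $1<p<\infty$. For $p=2$ we have $w_j=1$, so they are pairwise orthogonal.

Now tensor all the data with $M_d$. The bounds \eqref{eq:Mb} and \eqref{eq:Pi} are unchanged, and the construction produces the spaces $M_d\otimes Y_I$. This proves \eqref{eq:main} for $\A$, with a constant independent of $d$.

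\medskip\noindent
\textbf{Step 4.} We pass from $\A$ to $\N=L(\F_n)$. Put $\M=L(\F_\infty)$. Each of the groups $\F_n$ and $\F_\infty$ is isomorphic to a subgroup of the other. So Lemma~\ref{lem:pel} gives $\N\sim\M$.

In the same way $\M$ embeds in $L(\F)$, and hence in $\A$. Conversely, choose pairwise orthogonal projections $e_j,e_j'\in\M$, $j\in\Z$, of trace $2^{-|j|-3}$. This is possible because the traces add up to $3/4$. The corner $e_j\M e_j\cong\M$ contains $L(\F)$. The $\mathrm{II}_1$ factor $e_j'\M e_j'$ contains the finite-dimensional algebra $L(\Gamma_{m(j)})$ with its normalized trace. Thus $\A$ embeds in $\M$, and Lemma~\ref{lem:pel} gives $\A\sim\M$.

Let $U:\A\to\N$ implement $\A\sim\N$. It is unitary on $L_2$, and extends to a complete isomorphism on every $L_p$. Any enumeration $(H_k)$ of the spaces $UJY_I$ has the required properties.
\end{proof}

\section{Applications of Theorems \ref{thm:umd} and \ref{thm:main}}\label{sec:app}

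\subsection{Virtually free groups and symmetric spaces}

\begin{corollary}\label{cor:virtual}
Theorem~\ref{thm:main} holds for every amplification of a free group factor. It also holds for $L(\Gamma)$ when $\Gamma$ is a countable nonamenable virtually free group, such as $\mathrm{SL}_2(\Z)$.
\end{corollary}

\begin{proof}
Step~4 above needs only that $\N$ and $\M=L(\F_\infty)$ embed in each other. For large $i$, an amplification of $L(\F_n)$ is a corner of $M_{2^i}(L(\F_n))$, which embeds in $M_{2^i}(\M)\cong\M$. It also has a corner isomorphic to $eL(\F_n)e$, with $e\in\M\subset L(\F_n)$ of trace $2^{-i}$, and this corner contains $e\M e\cong\M$. If $\F_n$, $n\geq2$, has finite index $k$ in $\Gamma$, there are trace-preserving inclusions $L(\F_n)\subset L(\Gamma)\subset M_k(L(\F_n))$.
\end{proof}

\begin{corollary}\label{cor:LP}
Let $\N$ and $(H_k)$ be as in Theorem~\ref{thm:main}, and let $Q_k$ be the orthogonal projection onto $H_k$.
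\begin{enumerate}
\item For $2\le p<\infty$ and $x\in L_p(\N)$, with constants independent of $x$,
\[
 \|x\|_p\approx\Big\|\Big(\sum_k|Q_kx|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum_k|(Q_kx)^*|^2\Big)^{1/2}\Big\|_p .
\]
\item Let $E$ be a separable symmetric Banach function space on $(0,1)$ which is an interpolation space for $(L_p,L_q)$, where $1<p<q<\infty$. Then $(H_k)$ is a UFDD of $E(\N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:main}, $\|x\|_p$ is equivalent to the average of $\|\sum_k\eps_kQ_kx\|_p$ over all signs. Lust-Piquard's Khintchine inequality (see \cite{PX03}) then gives (1).

For (2), the space $E(\N)$ is an interpolation space for $(L_p(\N),L_q(\N))$ by \cite{DDP}. So the sign changes are uniformly bounded on $E(\N)$. The span of the $H_k$ is dense in $L_q(\N)$, and hence in $E(\N)$.
\end{proof}

\subsection{Properly infinite algebras and McDuff factors}
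In this subsection $\M$ is an arbitrary von Neumann algebra and $L_p(\M)$ is its Haagerup space. Call $\M$ \emph{self-similar} if it contains infinitely many pairwise orthogonal projections $e_i$ with $e_i\M e_i\cong\M$. Properly infinite algebras, and in particular all algebras of type III, are self-similar. So are $\mathrm{II}_1$ factors with nontrivial fundamental group, and in particular McDuff factors.

\begin{corollary}\label{cor:vn}
Let $\M$ be self-similar and $1<p<\infty$. Then $L_p(\M)$ has a UFDD if and only if it has an FDD.
\end{corollary}

\begin{proof}
Put $X=L_p(\M)$. The map $x\mapsto\sum_ie_ixe_i$ is a contractive projection of $X$ onto a subspace isometric to $\ell_p(X)$. Hence, for some $W$,
\[
 X\cong\ell_p(X)\oplus W\cong\ell_p(X)\oplus\ell_p(X)\oplus W\cong\ell_p(X)\oplus X\cong\ell_p(X).
\]
Since $X$ is UMD, Theorem~\ref{thm:umd} applies.
\end{proof}

\begin{corollary}\label{cor:examples}
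Let $1<p<\infty$. Then $L_p(\M)$ has a UFDD in each of the following cases.
\begin{enumerate}
\item $\M=\mathcal R\bar\otimes L(\Gamma)$ or $\M=B(\ell_2)\bar\otimes L(\Gamma)$, where $\Gamma$ is a countable group with the Haagerup--Kraus approximation property and $L(\Gamma)$ is QWEP.
\item $\M$ is hyperfinite and properly infinite, with separable predual.
\end{enumerate}
\end{corollary}

\begin{proof}
These algebras are self-similar, so it suffices to find an FDD. In case (1), $L_p(L(\Gamma))$ has a basis whose partial sum projections $P_k$ are uniformly completely bounded \cite{JR}. Let $\mathcal E_k$ be the expectation of $\mathcal R$ onto $M_{2^k}$, or the compression of $B(\ell_2)$ to $M_k$. The operators $\mathcal E_k\otimes P_k$ are the partial sum projections of an FDD. In case (2), $L_p(\M)$ has a basis by \cite{JNRX}.
\end{proof}

\subsection{Bochner spaces and complemented subspaces of \texorpdfstring{$L_p$}{Lp}}
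Aldous \cite{Ald} proved that $X$ is UMD if $L_q([0,1];X)$ has an unconditional basis. The converse holds when $X$ itself has an unconditional basis; see \cite[Introduction]{Bou}. For decompositions, no unconditionality need be assumed of $X$.

\begin{corollary}\label{cor:bochner}
Let $X$ have an FDD and let $1<q<\infty$. Then $L_q([0,1];X)$ has a UFDD if and only if $X$ is UMD.
\end{corollary}

\begin{proof}
Put $Z=L_q([0,1];X)$. Tensoring the dyadic conditional expectations with the partial sum projections of $X$ gives an FDD of $Z$. Also, $Z$ is isometric to $\ell_q(Z)$. If $X$ is UMD, so is $Z$, and Theorem~\ref{thm:umd} gives a UFDD.

The other direction is Aldous' argument. Suppose that $Z$ has a UFDD with constant $C$. Let $d_k=r_k\phi_k(r_1,\dots,r_{k-1})$, $k\le N$, be dyadic martingale differences, where the $r_k$ are the Rademacher functions. For each simple $f\in Z$, the sequence $(r_nf)$ is weakly null. We may therefore choose $n_1<\dots<n_N$ successively so that the functions $r_{n_k}\phi_k(r_{n_1},\dots,r_{n_{k-1}})$ are as close as we wish to successive blocks of the UFDD. These functions have the same joint distribution as $(d_k)$. Hence $\|\sum_k\eps_kd_k\|_Z\le C\|\sum_kd_k\|_Z$ for all signs, and $X$ is UMD.
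\end{proof}

\begin{corollary}\label{cor:Lp}
Let $X$ be a complemented subspace of $L_p[0,1]$, $1<p<\infty$. Then $\ell_p(X)$ has a UFDD. In particular, $X$ has a UFDD whenever $X\cong\ell_p(X)$.
\end{corollary}

\begin{proof}
The space $X$ is UMD, and it has a basis by \cite{JRZ}. Apply Theorem~\ref{thm:umd}.
\end{proof}

\begin{remark}
The infinitely many copies are essential to our construction. We do not know whether a UMD space with a basis must itself have a UFDD, nor whether Corollary~\ref{cor:vn} holds for every $\mathrm{II}_1$ factor. Also, the projections in Theorem~\ref{thm:main} are not claimed to be Fourier multipliers, so the theorem does not address the ball multiplier problem discussed in \cite{GP}.
\end{remark}

\end{document}
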